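# Deterministic Gibbs sampling and polynomial threshold functions in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for the probability that a polynomial of fixed degree in independent, finitely valued variables is nonnegative. It has error $\varepsilon$ and runs in time polynomial in $1/\varepsilon$ and the input length. This settles, for every fixed degree, the problem of deterministic approximate counting for polynomial threshold functions. We prove the same result for two-valued, finite-range Gibbs measures on $\mathbb Z^D$ under Dobrushin's uniqueness condition. The second proof couples copies of the Gibbs sampler.

## 1. Introduction

Let $\mu$ be a probability measure on $E^N$, where $E$ is finite and $N$ is large. Consider an observable of *degree at most $d$*,
$$f(x)=\sum_{|A|\le d}f_A(x^A),\qquad x^A=(x^i)_{i\in A}.\tag{1.1}$$
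For $E=\{-1,1\}$ these are the polynomials of degree at most $d$, and $1_{f\ge0}$ is called a *polynomial threshold function*. We wish to compute $\mu(f\ge0)$. Its exact value is #P-hard to obtain, already for $d=1$ and uniform $\mu$.

With randomness, approximation is easy. The Gibbs sampler visits the coordinates in a fixed order and redraws $x^i$ from its conditional law $\mu_i(\cdot|x)$ given the others. One pass is called a *sweep*. Wang and Wu [23] proved that, under Dobrushin's condition, $O(\log(N/\varepsilon))$ sweeps bring it within $\varepsilon$ of $\mu$. Then $O(\varepsilon^{-2})$ independent runs estimate $\mu(f\ge0)$ within $O(\varepsilon)$.

We ask whether a *deterministic* algorithm can do this in time polynomial in $1/\varepsilon$ and the input length, for fixed $d$, in two situations:

1. $\mu$ is a product measure (the free case);
2. $\mu$ is a lattice Gibbs measure satisfying Dobrushin's condition.

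For the uniform measure on $\{-1,1\}^N$, question (1) is a basic problem of derandomization. The answer is positive for $d=1$ [10]. For $d\ge2$ it has been studied through pseudorandom generators [12, 13, 17, 20] and through regularity lemmas and central limit theorems [5, 6, 21]. To our knowledge it has remained open even for $d=2$.

Our approach to question (2) uses the idea of [23], which is close to Marton's coupling [16]: two copies of the scan are coupled one coordinate at a time, and only their difference is followed.

In the free case, two copies with different pasts can be given the same future. The difference of the two values of $f$ then has degree at most $d-1$ in that future. By induction on $d$, we can *compute* the distance between two pasts. These distances let us replace the random updates by a greedy choice.

In the dependent case, the coupling and the Dobrushin matrix show that few spins remember the distant past. We use this to rewrite a whole run of the sampler so that every spin depends on a bounded number of independent variables, each with polynomially many values. This reduces question (2) to question (1).

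Section 2 contains the statements and the comparison with earlier work. Section 3 contains the proofs.

## 2. Main results

All algorithms are deterministic and all data are rational. An observable is given by the tables of the $f_A$ in (1.1). We write $L\ge N$ for the binary length of the whole input, and take $1/\varepsilon\ge2$ to be an integer. We put $\mathbf e(y)=\exp(2\pi\sqrt{-1}\,y)$ and $d_{\rm TV}(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$.

### 2.1. Dobrushin's condition on the lattice

In question (2), $E=\{-1,1\}$ and the coordinates are indexed by a set $\Lambda\subset\mathbb Z^D$ of $N$ sites. Distances are taken in the supremum norm. The measure is given by $\Lambda$ and by tables of its conditional laws $\mu_i(\cdot|x)$, defined for all $x$. Dobrushin's coefficients [7] are
$$c_{ij}=\max_{x=y\text{ off }j}|\mu_i(1|x)-\mu_i(1|y)|.$$
For constants $R\ge1$ and $r<1$ we assume:

**(H1)** $\mu_i(\cdot|x)$ depends only on the $x^j$ with $0<|j-i|\le R$;

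**(H2)** $\max_i\sum_jc_{ij}\le r$.

Changing one coordinate at a time gives
$$|\mu_i(1|x)-\mu_i(1|y)|\le\sum_jc_{ij}1_{x^j\ne y^j}.\tag{2.1}$$

### 2.2. Empirical means in a Hilbert space

By Maurey's lemma [18], a convex combination of unit vectors of a Hilbert space lies within $m^{-1/2}$ of an average of $m$ of them, repetitions being allowed. Such an average can be found greedily from the inner products; see Barron [2] and the kernel herding of Chen, Welling and Smola [4]. Lemma 3.3 below is the version we need, in which the inner products are known only approximately.

### 2.3. Main results

**Theorem 2.1 (Free case).** *Fix $d,k\ge1$. Let $\mu=\rho_1\otimes\cdots\otimes\rho_N$ on $E^N$, where $E$ and the $\rho_i$ are part of the input.*

*(a) For $f$ of degree at most $d$, one can compute $\mu(\mathbf e(f))$ within $\varepsilon$ in time*
$$(N/\varepsilon)^{O(2^d)}\,|E|^{O(d)}\,L^{O(1)}.$$

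*(b) For $f_1,\dots,f_k$ of degree at most $d$, one can compute*
$$\mu(f_1\ge0,\dots,f_k\ge0)$$
*within $\varepsilon$ in time $(L/\varepsilon)^{K}$, where $K$ depends only on $d$ and $k$.*

No assumption is made on the size or the regularity of the coefficients.

**Remark 2.2.** Take $k=1$, $d\ge2$ fixed and $\mu$ uniform on $\{-1,1\}^N$. Up to factors polynomial in $L$, the earlier bounds known to us are the following.

- Meka and Zuckerman [17] obtain time $N^{\varepsilon^{-O(d)}}$. Kane [12] obtains $N^{O_d(\varepsilon^{-c})}$ with an absolute constant $c$. Further improvements are in [13], for $d=2$, and in [21].
- De, Diakonikolas and Servedio [5] obtain $N^{O(1)}2^{\mathrm{poly}(1/\varepsilon)}$ for $d=2$. De and Servedio [6] obtain $C(d,\varepsilon)N^{O(d)}$ for every $d$, with $C$ growing very rapidly in $1/\varepsilon$.
- The generator of Servedio and Tan [20] gives $\exp\big(2^{O(\sqrt{\log N})}+\log^{O(1)}(1/\varepsilon)\big)$.

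None of these is polynomial when $\varepsilon=1/N$.

**Remark 2.3.** The error has to be additive. For $d\ge2$, any relative approximation would decide the maximum cut problem. Likewise, a running time polynomial in $\log(1/\varepsilon)$ would give exact counting.

The theorem has two limitations. Its exponent is exponential in $d$, so for constant $\varepsilon$ and large $d$ the dependence on $N$ in [6] is better. Also, the algorithm reads $f$, so it does not give a pseudorandom generator.

**Remark 2.4.** The ingredients have a history. Lacoste-Julien, Lindsten and Bach [14] use herding in place of resampling in particle filters. Yin and Zhang [24] recently used compression of sums of products for deterministic counting in spin systems. Lowering the degree of a phase by the Cauchy–Schwarz inequality is Weyl's differencing, used in pseudorandomness in [1, 22]. Gopalan, Kane and Meka [9] treat linear threshold functions through characteristic functions.

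Our point is that herding and differencing fit together: the inner products needed to herd in degree $d$ are instances of the same problem in degree $d-1$.

We now turn to dependent coordinates.

**Theorem 2.5 (Dobrushin case).** *Fix $D,R,d,k\ge1$ and $r<1$. Let $\mu$ on $\{-1,1\}^\Lambda$ satisfy* (H1) *and* (H2)*. The following can be done in time polynomial in $L/\varepsilon$.*

*(a) Construct integers $J,M$ and tables of functions $\phi_i:\{1,\dots,M\}^J\to\{-1,1\}$, $i\in\Lambda$, such that each $\phi_i$ depends on at most $w=w(D)$ coordinates and, for uniform $\xi$,*
$$d_{\rm TV}\big(\text{law of }(\phi_i(\xi))_{i\in\Lambda},\ \mu\big)\le\varepsilon.$$

*(b) For $f,f_1,\dots,f_k$ of degree at most $d$, compute $\mu(\mathbf e(f))$ and $\mu(f_1\ge0,\dots,f_k\ge0)$ within $\varepsilon$.*

**Remark 2.6.** Deterministic algorithms are known for partition functions and local marginals in uniqueness regimes, see [8, 24], and for total variation distances between spin systems [15]. In Theorem 2.5 the monomials of $f$ may join arbitrary sites, with arbitrary coefficients. Thus $\mu(\mathbf e(f))$ is a partition function with complex interactions that are neither small nor of finite range. It may vanish, so zero-free interpolation does not apply to it directly.

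**Remark 2.7.** Reading a coupled sampler backward in time comes from Propp and Wilson [19]. It was used for finitary codings by van den Berg and Steif [3], and for derandomization by Feng, Guo, Wang, Wang and Yin [8]. There a spin may read logarithmically many random variables. The bounded number in part (a) is essential here, because it enters the degree in Theorem 2.1. Our proof uses the geometry of $\mathbb Z^D$. We do not know whether part (b) holds on all graphs of bounded degree.

## 3. Proofs of the main results

### 3.1. The coupling

In the setting of Section 2.1, attach to each update an independent uniform variable $U\in[0,1]$. The update of site $i$ sets $x^i=1$ if and only if $U\le\mu_i(1|x)$. Use the same variables for all starting configurations. For any two of them, this is the coordinatewise optimal coupling of [23].

As with bounding chains [11], call a site *undetermined* at a given moment if the copies do not all agree there.

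**Lemma 3.1.** *Under* (H2)*, each site is undetermined after $n$ sweeps with probability at most $r^n$. In particular, from any starting point, the law after $n$ sweeps is within $Nr^n$ of $\mu$ in $d_{\rm TV}$.*

*Proof.* Let $W$ be the undetermined set just before an update of $i$. By (2.1), the thresholds $\mu_i(1|x)$ of all copies lie in an interval of length at most $\sum_{j\in W}c_{ij}$. Site $i$ becomes undetermined only if $U$ falls in this interval.

So, if $q_j$ is the probability that $j$ is undetermined, the update replaces $q_i$ by at most $\sum_jc_{ij}q_j$ and leaves the other $q_j$ unchanged. This is the matrix recursion of [23, Section 3.1]. If all $q_j\le a$ at the start of a sweep, they remain at most $a$, and each becomes at most $ra$ when it is updated. This proves the first claim. For the second, start one copy from the invariant law $\mu$. ∎

In the free case the coupling simply gives all copies the same new value $Y^j\sim\rho_j$ at coordinate $j$.

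**Lemma 3.2.** *Let $f$ have degree at most $d$, with $d\ge1$, and let $x,y\in E^i$. Then $f(x,\cdot)-f(y,\cdot)$ has degree at most $d-1$ on $E^{N-i}$.*

*Proof.* The terms $f_A$ with $A\cap\{1,\dots,i\}=\varnothing$ cancel. Every other term involves at most $d-1$ of the last $N-i$ coordinates. ∎

### 3.2. Proof of Theorem 2.1

**Lemma 3.3.** *Let $v_1,\dots,v_n$ be unit vectors of a complex Hilbert space, let $(p_a)$ be a given probability vector, and put $\bar v=\sum_ap_av_a$. Suppose all the numbers $\operatorname{Re}\langle v_a,v_b\rangle$ are known within $1/(2m)$. Then, in time polynomial in $m$ and the length of these data, one can find $a_1,\dots,a_m$ with*
$$\Big\|\frac1m\sum_{s=1}^mv_{a_s}-\bar v\Big\|\le\frac3{\sqrt m}.$$

*Proof.* Put $u_a=v_a-\bar v$. Then $\|u_a\|\le2$, and the numbers $\operatorname{Re}\langle u_a,u_b\rangle$ are known within $2/m$.

Suppose $a_1,\dots,a_s$ have been chosen, and let $\sigma_s=u_{a_1}+\dots+u_{a_s}$. The numbers $\operatorname{Re}\langle\sigma_s,u_a\rangle$ have $p$-average zero and are known within $2s/m$. Let $a_{s+1}$ minimize the computed value. Its true value is at most $4s/m$, so
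$$\|\sigma_{s+1}\|^2\le\|\sigma_s\|^2+8s/m+4.$$
Summing over $0\le s<m$ gives $\|\sigma_m\|^2\le8m$. ∎

**Proof of part (a).** We use induction on $d$. In degree $0$, $f$ is constant and we evaluate $\mathbf e(f)$ numerically.

Let $d\ge1$ and $m=36N^2/\varepsilon^2$. We carry out one sweep, constructing for $i=1,\dots,N$ an empirical measure $\nu_i$ of $m$ points of $E^i$. Let $\nu_0$ be the unit mass at the empty word, and put
$$I_i=\int\mathbf e(f)\,\mathrm d(\nu_i\otimes\rho_{i+1}\otimes\cdots\otimes\rho_N).$$
Then $I_0=\mu(\mathbf e(f))$, while $I_N$ is an explicit average of $m$ numbers.

Suppose $\nu_{i-1}$ is known. The measure $p=\nu_{i-1}\otimes\rho_i$ has at most $m|E|$ atoms. To each atom $x$ associate the unit vector
$$v_x=\mathbf e(f(x,\cdot))\in L^2(\rho_{i+1}\otimes\cdots\otimes\rho_N).$$
If $Y=(Y^{i+1},\dots,Y^N)$ is the common future in the coupling, then
$$\langle v_x,v_y\rangle=\mathbb E\,\mathbf e\big(f(x,Y)-f(y,Y)\big).\tag{3.1}$$
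By Lemma 3.2 and the induction hypothesis, we can compute all the numbers (3.1) within $\varepsilon'=1/(2m)$. Let $\nu_i$ be the empirical measure of the points $x_1,\dots,x_m$ given by Lemma 3.3.

Since $I_{i-1}=\mathbb E\,\bar v(Y)$, the Cauchy–Schwarz inequality gives
$$|I_i-I_{i-1}|=\Big|\mathbb E\Big[\frac1m\sum_sv_{x_s}(Y)-\bar v(Y)\Big]\Big|\le\frac3{\sqrt m}=\frac{\varepsilon}{2N}.$$
Hence $|I_N-I_0|\le\varepsilon/2$. We output $I_N$, evaluated within $\varepsilon/2$.

It remains to bound the time. A call at accuracy $\varepsilon$ makes at most $N(m|E|)^2$ calls in one degree less, at accuracy $\varepsilon'=\varepsilon^2/(72N^2)$. The quantity $u=72N^2/\varepsilon$ is at most squared from one level of the recursion to the next. So the total number of calls is $u^{O(2^d)}|E|^{2d}$.

Every phase that occurs is a signed sum of at most $2^d$ restrictions of subsums of (1.1). All empirical weights in a call equal $1/m$, so no long denominators accumulate during a sweep. The work within a call is therefore polynomial in its $m$ and in $2^dL$. This gives the stated bound. ∎

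The values of $f$ may span exponentially many integers, so we cannot invert its characteristic function on a grid of frequencies. Instead we treat the binary digits of the frequency as additional coordinates.

**Lemma 3.4.** *Let $q\ge1$ be an integer and $0<\delta<1$. In time polynomial in $q$ and $1/\delta$, one can construct finitely many rational weights $\gamma_I\in(0,1]$ and rational affine functions $t_I$ of a string of independent fair bits, such that*
$$\Big|\operatorname{sgn}y-\frac2\pi\sum_I\gamma_I\,\mathbb E\sin(2\pi t_Iy)\Big|\le\delta\qquad\text{for }1\le|y|\le2^q.$$

*Proof.* We start from
$$\operatorname{sgn}y=\frac2\pi\int_0^\infty\frac{\sin(2\pi ty)}t\,\mathrm dt.$$
Let $a=\lceil\log_2(16/\delta)\rceil$. The integral over $[0,2^{-a-q}]$ has modulus at most $2\pi2^{-a}$. By integration by parts, the integral over $[2^a,\infty)$ has modulus at most $2^{-a}/\pi$. Dropping both costs at most $\delta/2$.

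The remaining range consists of $n=2a+q$ intervals $[2^j,2^{j+1}]$. Cut each into $n'=\lceil4n/\delta\rceil$ equal parts $I=[\alpha,\alpha+\lambda]$, and put $\gamma_I=\lambda/\alpha\le1/n'$. Replacing $1/t$ by $1/\alpha$ costs at most $\gamma_I^2$ on $I$, hence at most $n/n'\le\delta/4$ in total. The integral over $I$ is now $\gamma_I\,\mathbb E\sin(2\pi ty)$, with $t$ uniform on $I$.

Finally, replace $t$ by
$$t_I=\alpha+\lambda\sum_{j=1}^{n''}2^{-j}\beta_j,\qquad n''=q+a+\lceil\log_2(32n/\delta)\rceil,$$
where the $\beta_j$ are the binary digits of $(t-\alpha)/\lambda$. This moves $t$ by at most $2^{a-n''}$. Since $\sum_I\gamma_I\le n$, it costs at most $2\pi n2^{q+a-n''}\le\delta/4$. ∎

**Proof of part (b).** After clearing denominators, the $f_j$ are integer valued. Put $g_j=2f_j+1$. Then $1\le|g_j|\le2^q$ with $q=O(L)$, and
$$1_{f_1\ge0,\dots,f_k\ge0}=\prod_{j=1}^k\frac{1+\operatorname{sgn}g_j}2.$$
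Replace each sign by its approximation from Lemma 3.4, with $\delta=\varepsilon/(2k)$ and with independent bits for different $j$. At every point the product changes by at most $(1+\delta/2)^k-1\le\varepsilon/2$.

Expand the product, write the sines as exponentials and integrate. We obtain a linear combination, with coefficients of modulus at most $1$, of polynomially many terms
$$\mathbb E\,\mathbf e\Big(\sum_{j\in S}\pm\,t_{I_j}\,g_j(X)\Big),\qquad X\sim\mu,\quad S\subset\{1,\dots,k\}.$$
Each phase has degree at most $d+1$ in the independent variables formed by the coordinates of $X$ and the bits. We may assume $|E|\ge2$ and regard the bits as $E$-valued. Part (a) computes each term to any inverse polynomial accuracy, and hence the whole combination within $\varepsilon/2$. ∎

### 3.3. Proof of Theorem 2.5

Until the proof of part (b), implied constants depend only on $D,R,r$, and factors polynomial in $L$ are omitted from running times.

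**Cells.** Scan $\Lambda$ one residue class modulo $R+1$ after another. Sites of the same class do not read each other, so in one sweep information travels a distance at most $v=R(R+1)^D$. Put $b=3^D$ and $\theta=2^{-b-1}$, and fix an integer $T\ge1$ with
$$(vT)^Dr^T\le(\theta/2)^b.\tag{3.2}$$

Call $T$ sweeps a *round*. We run $H$ rounds from the configuration $x\equiv1$ and number them backward, so that round $1$ is performed last. Set
$$h=\lceil1+D\log_2(2H)\rceil,\qquad\ell=2(D+1)h+1,$$
and take $H$ to be the least positive integer with
$$2^H\ge10(D+1)N/\varepsilon,\qquad(D+1)\ell\le H.\tag{3.3}$$
Then $2^{O(H)}$ is polynomial in $N/\varepsilon$. Since $r^T\le1/2$, Lemma 3.1 shows that the law of the final configuration $Z$ is within $N2^{-H}$ of $\mu$.

Partition $\mathbb Z^D$ into boxes of side $vT$, indexed by $z\in\mathbb Z^D$. From now on, distances refer to these indices. A *cell* is a pair $(z,t)$ with $1\le t\le H$. Its *content* is the configuration in box $z$ at the end of round $t$. For $t<H$, its *children* are the $b$ cells $(z',t+1)$ with $|z'-z|\le1$.

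Of each uniform variable, only its position among the boundedly many thresholds $\mu_i(1|x)$ matters. The *letter* of a cell records these positions for all updates in the cell. The letters are independent, take boundedly many values, and have explicit rational laws.

The content of $(z,t)$ is a function of the $b$ letters at $(z',t)$, $|z'-z|\le1$, and of the configuration in those boxes at the start of round $t$. The latter is given by the contents of the children, or is known if $t=H$. Call the cell *good* if, for the actual values of these $b$ letters, the function is constant in that configuration. Otherwise call it *bad*. A cell whose box misses $\Lambda$ is good.

A *tree* is a set of cells with a root, in which every other cell is a child of some cell of the set. A *forest* $W$ is a possibly empty family of disjoint trees, and $|W|$ is its total number of cells.

**Lemma 3.5.** *(a) A given set of $n$ cells is entirely bad with probability at most $(\theta/2)^n$.*

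*(b) Let $S$ be a finite set of cells and $j\ge1$. The sum of $\theta^{|W|}$ over all forests with roots in $S$, whose trees all have at least $j$ cells, is at most $(1+2^{1-j})^{|S|}$.*

*Proof.* (a) By Lemma 3.1, a cell is bad with probability at most $(vT)^Dr^T$. At least $n/b$ of the given cells have $z$ in the same residue class modulo $3$. Their badness depends on disjoint sets of letters, and (3.2) gives the claim.

(b) A tree is determined by its root together with the list, in breadth-first order, of which children of each cell belong to it. So there are at most $2^{bn}$ trees with $n$ cells and a given root. Each root contributes a factor at most $1+\sum_{n\ge j}2^{bn}\theta^n=1+2^{1-j}$. ∎

To *explore* from a set of cells of one round, examine them in a fixed order. To examine a cell, read its $b$ letters and, if it is bad, queue those of its children that have not yet been queued. The *transcript* records the positions and values of the letters read. It determines the contents of the starting cells.

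**Bricks.** For $s=0,\dots,D$, *slab* $s$ consists of the rounds $sh+1,\dots,(s+1)h$. Partition $\mathbb Z^D$ into cubes of side $(D+1)\ell$ with lowest corners in
$$s\ell(1,\dots,1)+(D+1)\ell\,\mathbb Z^D.$$
A *brick* $B$ is the product of such a cube, its *base*, with slab $s$. Let $\omega_B$ be the family of its letters. It takes at most $2^{O(h^{D+1})}\le2^{O(H)}$ values.

A cell $(z,sh+1)$ of $B$ is *inner* if the ball of radius $h$ around $z$ lies in the base. A *survivor* of $B$ is the last cell of a chain of $h$ bad cells that starts at an inner cell, each cell being a child of the preceding one. The set $S_B$ of survivors lies in $B$ and is a function of $\omega_B$ alone.

Now partition $\mathbb Z^D$ into cubes of side $H$. A *group* $G$ consists of the bricks of one slab whose bases have their lowest corner in one such cube. By (3.3), a group has at most $(2H)^D$ inner cells. Let $S_G=\bigcup_{B\in G}S_B$, and let $\tau_G$ be the transcript of the exploration from the children of $S_G$.

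Bricks and groups that contain no site of $\Lambda$ carry no randomness, and we omit them. At most $(D+1)N$ of each remain.

**Lemma 3.6.** *Each spin $Z^i$ is a function of at most $(D+1)2^D$ of the variables $\omega_B$ and of one pair $(S_G,\tau_G)$. These bricks and this group depend only on $i$.*

*Proof.* Let $i$ lie in box $z$, and let $Q$ be the ball of radius $(D+1)h$ around $z$. It has side $\ell$, so it meets at most $2^D$ bases of each slab.

In each coordinate direction, the walls of the $D+1$ partitions together are spaced $\ell$ apart, so at most one of them cuts $Q$. This excludes at most $D$ values of $s$. Hence $Q$ lies in the base of a brick $B$ of some slab $s$. Let $G$ be the group of $B$.

The content of $(z,1)$ is determined by the letters over $Q$ in rounds $1,\dots,sh$ and by the contents of the cells $(z',sh+1)$ with $|z'-z|\le sh$. These cells are inner cells of $B$. Evaluate them recursively, passing to the children of bad cells only. Within slab $s$ this reads only letters of $B$. The recursion leaves the slab only through survivors of $B$, and the contents of their children are determined by $(S_G,\tau_G)$. ∎

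**Lemma 3.7.** *For each group $G$, one can list in time $2^{O(H)}$ some values of $S_G$, and for each of them some values of $\tau_G$, so that $(S_G,\tau_G)$ is unlisted with probability at most $4\cdot2^{-H}$.*

*Proof.* Let $\mathcal F$ be the family of forests in the slab of $G$ whose roots are inner cells of $G$ and whose trees all have at least $h$ cells. By Lemma 3.5(b) and the choice of $h$,
$$\sum_{W\in\mathcal F}\theta^{|W|}\le\exp\big(2^{1-h}(2H)^D\big)\le3.\tag{3.4}$$

Consider all chains that define survivors. For each non-initial cell on such a chain, fix one predecessor on such a chain. Following predecessors from all survivors gives an entirely bad forest $W\in\mathcal F$, whose cells in the deepest round of the slab are exactly $S_G$.

By (3.4), at most $3\theta^{-H}$ forests in $\mathcal F$ have $|W|\le H$. They can be enumerated in time $2^{O(H)}$ by adding one tree at a time. We list their sets of cells in the deepest round, each of which has size at most $H$. By Lemma 3.5(a) and (3.4), $S_G$ is unlisted with probability at most
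$$\sum_{W\in\mathcal F,\ |W|>H}(\theta/2)^{|W|}\le3\cdot2^{-H}.$$

Fix a listed value of $S_G$. The exploration starts from at most $bH$ cells and reads letters of deeper rounds, which are independent of $S_G$. The bad cells it examines form a forest rooted in the starting set. By Lemma 3.5 with $j=1$, there are more than $(b+1)H$ of them with probability at most $2^{-(b+1)H}2^{bH}=2^{-H}$.

Otherwise the exploration reads $O(H)$ letters, and each position read is determined by the earlier values. There are $2^{O(H)}$ such transcripts, and we list them all. ∎

**Lemma 3.8.** *The variables $S_G$, $\tau_G$, $\omega_B$ can be ordered, and each can be assigned a set of earlier variables called its parents, so that:*

*(a) the conditional law of a variable given all earlier ones depends only on its parents;*

*(b) the number of ancestors of a variable is bounded in terms of $D$;*

*(c) given listed values of the parents, of positive joint probability, the conditional probability of each listed value is computable in time $2^{O(H)}$. Here all values of $\omega_B$ count as listed.*

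*Proof.* The *zone* of $G$ is the set of all cells, in any round, within distance $3H$ of the bases of $G$. It contains the bricks of $G$, every cell whose letter $\tau_G$ can read, and every brick containing such a cell. Call two groups *adjacent* if their zones meet. The degree of this graph is bounded in terms of $D$, so it has a greedy proper colouring with boundedly many colours.

Order the variables as follows: first all the $S_G$, then the $\tau_G$ by increasing colour, and last the $\omega_B$.

Call *atoms* the variables $\omega_B$ and the individual letters outside the slabs. The atoms are independent. The $S_G$ are functions of disjoint sets of atoms, so they are independent and need no parents.

Prescribing all the $S_G$ amounts to prescribing each $S_B$, which is one condition on each $\omega_B$. Once this is done, prescribing a transcript amounts to prescribing the values of certain letters. Thus the conditioning event is always an intersection of events on single atoms, and *the atoms remain independent*. The conditional law of an atom is its original law, conditioned on those of its letters already read and, for a brick $B$, on $S_B$.

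It follows that the law of $\tau_G$ depends only on $S_G$, on the $S_{G'}$ with $G'$ adjacent to $G$, and on the $\tau_{G'}$ with $G'$ adjacent and of smaller colour. Likewise, for $B\in G$, the law of $\omega_B$ depends only on the pairs $(S_{G'},\tau_{G'})$ with $G'$ equal or adjacent to $G$. Taking these variables as parents proves (a).

The number of parents and the length of any chain of parents are bounded in terms of $D$. This proves (b).

Finally, each probability in (c) is a product of $H^{O(1)}$ conditional probabilities for single atoms. Each factor is found by enumerating the $2^{O(H)}$ values of that atom. ∎

**Proof of part (a).** There are $J\le3(D+1)N$ variables in Lemma 3.8. Let $\Gamma=2^{O(H)}$ bound the lengths of their lists, and put $M=\lceil2J\Gamma/\varepsilon\rceil$.

Generate the variables in order, the $j$th from its parents and an independent uniform $\xi_j\in\{1,\dots,M\}$. A listed value of conditional probability $p$ is assigned $\lfloor Mp\rfloor$ values of $\xi_j$. The remaining values of $\xi_j$ produce a failure symbol. A failed parent, or parent values of probability zero, also produce failure.

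Define $\phi_i(\xi)$ by the function of Lemma 3.6, with value $1$ if one of its arguments has failed or the arguments are inconsistent. By Lemmas 3.6 and 3.8(b), $\phi_i$ depends on a fixed set of at most $w(D)$ coordinates. Its table has at most $M^{w}$ entries, each computable in polynomial time.

Couple the generated variables with the true ones, one at a time. A first disagreement requires either an unlisted true value or a rounding loss, and the latter has probability at most $\Gamma/M$ at each step. Lemmas 3.1 and 3.7 and (3.3) now give
$$d_{\rm TV}\big(\text{law of }\phi(\xi),\mu\big)\le N2^{-H}+4(D+1)N2^{-H}+\frac{J\Gamma}M\le\varepsilon.\qquad∎$$

**Proof of part (b).** Apply part (a) with accuracy $\varepsilon/4$. Replacing $\mu$ by the law of $\phi(\xi)$ changes each of the desired quantities by at most $\varepsilon/2$. If $f$ has degree at most $d$, then $f\circ\phi$ has degree at most $dw$ on $\{1,\dots,M\}^J$, and its tables can be computed in polynomial time. Theorem 2.1, applied with accuracy $\varepsilon/2$, completes the proof. ∎
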